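\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Qb}{\overline{\bf Q}}
\newcommand{\ch}{\widehat{\rm ch}}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\bf #1}\medskip}
\newcommand{\sub}[1]{\bigskip{\bf #1}\medskip}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}\ }
\title{$\eta$-invariant and complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k\geq 2$ the Atiyah-Patodi-Singer invariants of flat
$SU(k)$ bundles over stably parallelizable $(2k-1)$-manifolds span an infinite
dimensional vector space over $\Q$. This answers in all degrees the question of
Cheeger and Simons on the rationality of their invariants. We first give a closed
formula for a family of $\eta$ invariants, as periods of Eisenstein series at
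points of complex multiplication. We then show that, at almost all of these
points, $n$ such periods lie on no $\Q$-variety of bounded degree and of
dimension less than $(n-33)/6$.
\end{abstract}

\sect{\S 1. Introduction}

The $\eta$ invariant of [APS1] measures the asymmetry of the spectrum of a Dirac
operator. With flat coefficients it gives invariants of smooth manifolds, whose
definition we recall first.

Let $Y$ be a closed spin Riemannian manifold of dimension $2k-1$, with Dirac
operator $D$. Let $F$ be a unitary flat vector bundle over $Y$ and $D^F$ the
twisted operator. Write $\eta(D^F)$ for the value at $s=0$ of the meromorphic
continuation of $\sum_{\lambda\neq0}{\rm sgn}(\lambda)|\lambda|^{-s}$, where
$\lambda$ runs over the eigenvalues of $D^F$. Put
$\bar\eta(D^F)=\frac12(\dim\ker D^F+\eta(D^F))$. Then
$$\bar\eta_F(Y)=\bar\eta(D^F)-{\rm rk}(F)\,\bar\eta(D)\ \in\ \R/\Z\eqno(1.1)$$
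is independent of the metric [APS3]. For the Signature operator, the same
difference is a metric independent real number $\bar\eta_{{\rm Sign},F}(Y)$ [APS2].

These invariants can be expressed without the spectrum: by $K$-theory [APS3], by
differential characters [CS], and by a Chern-Simons current on a sphere [Z,
Section 4]. None of these expressions tells us which numbers occur. Flat line
bundles over a circle give arbitrary values, and products carry such values to
higher dimensions. To exclude this, suppose that $k\geq2$ and that $Y$ is stably
parallelizable. Then (1.1) is, mod $\Q$, the top degree Cheeger-Simons number of
$F$, and it is constant under deformations of $F$. It is rational if $F$ has finite
holonomy, or is pulled back from a smooth projective variety [R].

Whether such numbers can be irrational is a question going back to Cheeger and
Simons [CS]. A positive answer is predicted by Ramakrishnan's conjecture on the
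injectivity of the regulator (cf. [NY]). The problem is recorded as open, already
for $k=2$, in [MNT, Remark 1.7].

We show that {\it for every $k\geq2$, the invariants $\bar\eta_F(Y)$ of flat
$SU(k)$ bundles over stably parallelizable $(2k-1)$-manifolds span an infinite
dimensional $\Q$-subspace of $\R/\Q$}. If the rank of $F$ may vary, one explicit
manifold in each dimension suffices. See Theorem 5.1.

The proof has two steps. For $u\in\R$ and $y>0$, set
$$\Theta_k(u,y)=\sum_{\nu=1}^\infty\sigma_{2k-1}(\nu)\sin(2\pi\nu u)
\int_y^{\infty}e^{-2\pi\nu t}(t^2-y^2)^{k-1}dt,\eqno(1.2)$$
where $\sigma_{2k-1}(\nu)=\sum_{d|\nu}d^{2k-1}$. The first step (Theorem 3.3)
shows that when $u$ and $y^2$ are rational, a nonzero rational multiple of
$\Theta_k(u,y)$ is an $\eta$ invariant mod $\Q$. The second step (Theorem 4.1)
bounds the number of $y$ at which the numbers
$\Theta_k(u_1,y),\dots,\Theta_k(u_n,y)$ satisfy many algebraic relations. There
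are about $N^2$ values of $y^2$ of height at most $N$, while the singular modulus
$j(iy)$ has degree only about $N$. We show that the number of exceptional $y$ is
not much larger than this degree.

The first step assembles known tools. The link between $\eta$ invariants and
algebraic $K$-theory is studied in [JW]. Eisenstein classes are due to Beilinson
[B2], and Deninger [De] evaluated them on curves with complex multiplication. The
numbers (1.2) are closely related to the enhanced zeta values of Zagier and Gangl
[ZG]. Our passage to unitary groups is in the spirit of Borel and Yang [BY].

The second step is the main one. It belongs to the theory of $G$-functions ([Bom],
[An]), but it counts exceptional points, as in [BP], instead of treating one point.
It uses an auxiliary function of the type introduced by Waldschmidt [W], and a
Wronskian argument as in [BB].

In Section 2 we realize regulators as $\eta$ invariants. Section 3 gives the closed
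formula, Section 4 the counting theorem, and Section 5 the applications.
Throughout, $k\geq2$ is fixed.

\sect{\S 2. $\eta$ invariants and algebraic $K$-theory}

In a) and b) we recall the Cheeger-Simons classes and the regulator. In c) we show
that the real part of any regulator value comes from a flat $SU(k)$ bundle.

\sub{a). Cheeger-Simons classes}

A flat complex vector bundle $F$ has a class $\ch_k(F)$ in
$H^{2k-1}(\,\cdot\,,\C/\Q)$, defined in [CS]. It is natural and additive under
direct sums, and
$$\ch_k(\overline F^*)=\overline{\ch_k(F)}.\eqno(2.1)$$
Its imaginary part is represented by a nonzero constant times
${\rm Tr}[(g^{-1}\nabla g)^{2k-1}]$, where $g$ is any Hermitian metric on $F$
(cf. [BL, Section 1]). Thus it is a nonzero multiple of the Borel class, and it
corresponds to a nonzero invariant form on $SL_k(\C)/SU(k)$.

Let $F$ be unitary and $Y$ stably parallelizable of dimension $2k-1$. The rational
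Pontryagin classes of $Y$ vanish, so the index theorem for flat bundles ([APS3,
Theorem 5.3], [CS, Theorem 9.1]) gives
$$\bar\eta_F(Y)\equiv\pm\langle\ch_k(F),[Y]\rangle,\qquad
\bar\eta_{{\rm Sign},F}(Y)\equiv2^{k-1}\bar\eta_F(Y)\quad{\rm mod}\ \Q.\eqno(2.2)$$

\sub{b). The regulator}

Let $K$ be a subfield of $\C$, and write $K_*(K)_\Q=K_*(K)\otimes\Q$. Direct sum
makes $H_*(GL(K),\Q)$ a Hopf algebra whose primitive part is $K_*(K)_\Q$. Let
$$p:H_{2k-1}(GL(K),\Q)\longrightarrow K_{2k-1}(K)_\Q$$
be the projection along decomposable elements. Since $\ch_k$ is additive, there is
a linear map ${\rm reg}:K_{2k-1}(K)_\Q\to\C/\Q$ with
$$\langle\ch_k,z\rangle={\rm reg}(p(z)).\eqno(2.3)$$
We use two known facts about it.

First, up to a nonzero rational factor, $(2\pi i)^k\,{\rm reg}$ is Beilinson's
regulator with values in $\C/\Q(k)$. This is the comparison theorem of [Ta] for
${\rm Spec}\,\C$. Indeed, Karoubi's relative Chern character is the Chern-Simons
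integral of a topologically trivialized flat bundle, and relative $K$-theory maps
onto $K_{2k-1}(\C)$.

Second, let $K$ be a totally imaginary number field. For an embedding
$\sigma:K\to\C$ put $b_\sigma(\xi)={\rm Im}\,{\rm reg}(\sigma\xi)$. By Borel's
theorem [Bor], the forms $b_\sigma$, one for each infinite place, are a basis of
the dual of $K_{2k-1}(K)\otimes\R$.

\sub{c). From $K$-theory to flat $SU(k)$ bundles}

Let $Y_k$ be the manifold of real symmetric tridiagonal $2k\times2k$ matrices with
a fixed simple spectrum. It is closed, connected, of dimension $2k-1$ and stably
parallelizable ([To], [Da]). By a theorem of Gaifullin [G], every class in
$H_{2k-1}(X,\Z)$, for any path connected space $X$, has a positive multiple which
is the image of the fundamental class of a finite connected cover of $Y_k$.

\stat{Proposition 2.1} {\it For $\xi\in K_{2k-1}(\Qb)_\Q$ there are a finite
connected cover $Y$ of $Y_k$, a flat $SU(k)$ bundle $F$ over $Y$ and an integer
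$q\neq0$ such that}
$$\bar\eta_F(Y)\equiv q\,{\rm Re}\,{\rm reg}(\xi)\quad{\rm mod}\ \Q.\eqno(2.4)$$

{\it Proof}. Choose a finite Galois extension $K\subset\C$ of $\Q$ which contains
$i$ and over which $\xi$ is defined. Let $c$ be complex conjugation on $K$, and
$K_0=K\cap\R$. The automorphism $\iota(g)={}^t(cg)^{-1}$ of $GL(K)$ acts on
$K_{2k-1}(K)_\Q$ and commutes with $p$. Let $K^\iota$ be its space of invariants.

Let $\Gamma$ be a torsion free arithmetic subgroup of the special unitary group
$\{g\in SL_k(K):\iota g=g\}$ over $K_0$. This group is $SU(k)$ at each real place
of $K_0$ and $SL_k(\C)$ at each complex place. Since $K_0$ has a real place,
$\Gamma$ is cocompact. We claim that
$$p(H_{2k-1}(\Gamma,\Q))=K^\iota.\eqno(2.5)$$
The left side is clearly contained in the right side.

By (2.1), on $K^\iota$ we have $b_\sigma=-b_{\overline{\sigma c}}$. If $\sigma$
lies over a real place of $K_0$, then $\overline{\sigma c}=\sigma$, so
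$b_\sigma=0$ on $K^\iota$. Otherwise $\sigma$ and $\overline{\sigma c}$ give the
two places of $K$ over one complex place of $K_0$. Choose one embedding over each
complex place of $K_0$, say $\sigma_1,\dots,\sigma_t$. By Borel's theorem,
$(b_{\sigma_1},\dots,b_{\sigma_t})$ is injective on $K^\iota\otimes\R$.

On the compact manifold $\Gamma\backslash(SL_k(\C)/SU(k))^t$, the classes
$b_{\sigma_l}\circ p$ are represented by nonzero invariant forms pulled back from
different factors. These forms are harmonic and linearly independent. Hence
$p(H_{2k-1}(\Gamma,\R))$ maps onto $\R^t$, and (2.5) follows.

Now write $\xi+\iota\xi=p(z)$ with $z\in H_{2k-1}(\Gamma,\Q)$. By (2.1) and (2.3),
$\langle\ch_k,z\rangle=2\,{\rm Re}\,{\rm reg}(\xi)$. Represent a multiple of $z$ by
a finite cover $Y$ of $Y_k$. The inclusion $K\subset\C$ puts $\Gamma$ in $SU(k)$,
and so defines $F$. Then (2.4) follows from (2.2).\ \ Q.E.D.

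\sect{\S 3. A closed formula for a family of $\eta$ invariants}

In a) we recall the Eisenstein class and compute its periods on the fibers of a
Kuga-Sato variety. In b) we show that at points of complex multiplication certain
of these periods are regulators. The formula is deduced in c).

\sub{a). The Eisenstein class}

Let ${\bf H}$ be the upper half plane, and $A_\tau=\C/(\Z+\tau\Z)$ for
$\tau\in{\bf H}$. Put $w=2k-2$. Let ${\cal A}$ be the $w$-th fiber power of the
universal elliptic curve over $\Gamma(3)\backslash{\bf H}$. It is a smooth variety
over $\Qb$ with fibers $A_\tau^w$, on which we use coordinates $z_1,\dots,z_w$. Let
$$E(\tau)=1+\gamma_k\sum_{\nu\geq1}\sigma_{2k-1}(\nu)e^{2\pi i\nu\tau},\qquad
\gamma_k=-4k/B_{2k},$$
be the Eisenstein series of weight $2k$ and level one.

Beilinson's Eisenstein classes have arbitrary rational residues at the cusps, and
their de Rham realizations are the corresponding holomorphic Eisenstein series.
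Taking all residues equal gives the following.

\stat{Theorem 3.1} (Beilinson [B2], cf. [DS]) {\it There is a motivic cohomology
class ${\rm Eis}\in H^{w+1}_{\cal M}({\cal A},\Q(w+1))$ whose de Rham realization
is $(2\pi i)^{w+1}\Omega$, where}
$$\Omega=E(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_w.$$

The regulator of Eis lies in the Deligne cohomology group
$H^{w+1}_{\cal D}({\cal A},\Q(w+1))$. After division by $(2\pi i)^{w+1}$ it defines
a differential character with curvature $\Omega$ (cf. [EV]). That is, we get a
homomorphism $\chi$ from smooth rational $w$-cycles to $\C/\Q$ with
$\chi(\partial C)=\int_C\Omega$. As $\Omega$ vanishes on the fibers, $\chi$ is
defined on $H_w(A_\tau^w,\Q)$.

For a class $c\in H_w(A^w_\tau,\Q)$, transported over ${\bf H}$, set
$$P_c(\tau)=\int_cdz_1\wedge\dots\wedge dz_w.$$
This lies in the space $V_\Q$ of rational polynomials of degree at most $w$. The
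group $\{\pm1\}^w\rtimes S_w$ acts on the fibers, and it acts on
$dz_1\wedge\dots\wedge dz_w$ through a character. Let $e$ be the projector for this
character. Then $P_{ec}=P_c$, and $c\mapsto P_c$ identifies
$eH_w(A_\tau^w,\Q)={\rm Sym}^wH_1(A_\tau,\Q)$ with $V_\Q$. So we may define
$\Phi(\tau,P_c)=\chi(ec)$, evaluated in the fiber over $\tau$. By the curvature
formula,
$$\Phi(\tau,P)\equiv\int_0^\tau P(t)dt+\int_{i\infty}^\tau(E(t)-1)P(t)dt+\lambda(P)
\quad{\rm mod}\ \Q,\eqno(3.1)$$
where $\lambda:V_\Q\to\C/\Q$ is linear and independent of $\tau$.

The points $\tau$ and $\tau+3$ have the same fiber, so
$\Phi(\tau+3,P(\cdot-3))=\Phi(\tau,P)$. With (3.1) this gives
$\lambda(P(\cdot-3)-P)=0$. These differences fill out the polynomials of degree
less than $w$. Therefore
$$\lambda(P)\ \hbox{depends only on the coefficient of $t^w$ in $P$}.\eqno(3.2)$$

\sub{b). Points of complex multiplication}

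Let $\tau_0\in{\bf H}$ be quadratic over $\Q$, and let
$Q(t)=(t-\tau_0)(t-\bar\tau_0)\in\Q[t]$.

\stat{Proposition 3.2} {\it There is $\xi\in K_{2k-1}(\Qb)_\Q$ with
${\rm reg}(\xi)=\Phi(\tau_0,Q^{k-1})$.}

\medskip
{\it Proof}. The curve $A_{\tau_0}$ and its endomorphisms are defined over $\Qb$.
Take an endomorphism $\alpha\notin\Z$, and write $\alpha=a_1+a_2\tau_0$ and
$\alpha\tau_0=a_3+a_4\tau_0$ with integers $a_l$, $a_2\neq0$. Transport the class of
the graph of $\alpha$ to $A_\tau^2$. The integral of $dz_1\wedge dz_2$ over it is
$$(a_3+a_4\tau)-\tau(a_1+a_2\tau)=-a_2Q(\tau).$$
Let $Z\subset A_{\tau_0}^w$ be the product of $k-1$ copies of this graph. Then
$P_{[Z]}=(-a_2Q)^{k-1}$.

The cycle $eZ$ is a rational combination of abelian subvarieties of dimension
$k-1$. Restrict Eis to each of them, push forward to the point, and take the same
combination. This gives an element of
$H^1_{\cal M}({\rm Spec}\,\Qb,\Q(k))\subset K_{2k-1}(\Qb)_\Q$.

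Beilinson's regulator commutes with pull back and with proper push forward ([B1],
[Ja]). For a connected smooth projective variety $Z'$ of dimension $k-1$ one has
$$H^{2k-1}_{\cal D}(Z',\Q(2k-1))=H^{2k-2}(Z',\C/\Q(2k-1)),$$
and push forward to the point is $(2\pi i)^{1-k}\int_{Z'}$, up to sign. So the
Beilinson regulator of our element is $\pm(2\pi i)^k\chi(e[Z])$. By Section 2b), a
rational multiple of this element is the required $\xi$.\ \ Q.E.D.

\sub{c). The formula}

Let $u\in\Q$, $y>0$ and $y^2\in\Q$. We apply Proposition 3.2 at the two points
$\tau_\pm=\pm u+iy$, where $Q_\pm(t)=(t\mp u)^2+y^2$. In the difference
$$\Phi(\tau_+,Q_+^{k-1})-\Phi(\tau_-,Q_-^{k-1})$$
the terms $\lambda$ of (3.1) cancel, by (3.2). The first integrals of (3.1)
contribute $\int_{-u}^u(t^2+y^2)^{k-1}dt$, which is rational. What remains is
$$\int_{i\infty}^{iy}\big(E(t+u)-E(t-u)\big)(t^2+y^2)^{k-1}dt
=2(-1)^{k-1}\gamma_k\,\Theta_k(u,y).\eqno(3.3)$$
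The equality is obtained by integrating the Fourier series along the imaginary
axis. Thus the real number (3.3) is, mod $\Q$, a value of reg on
$K_{2k-1}(\Qb)_\Q$. Proposition 2.1 now gives the main result of this section.

\stat{Theorem 3.3} {\it Let $u\in\Q$, $y>0$ and $y^2\in\Q$. There are a finite
connected cover $Y$ of $Y_k$, a flat $SU(k)$ bundle $F$ over $Y$ and a rational
number $q\neq0$ such that}
$$\bar\eta_F(Y)\equiv q\,\Theta_k(u,y)\quad{\rm mod}\ \Q.\eqno(3.4)$$

\stat{Remark 3.4} Rational values are to be expected at special points. For
example, the ring class field of $(1+\sqrt{-15})/4$ is abelian over $\Q$, and
numerically $\Theta_2(1/4,\sqrt{15}/4)=0.00013020833\ldots$, which agrees with
$1/7680$. We make no use of this.

\sect{\S 4. Algebraic relations among the numbers $\Theta_k(u,y)$}

The counting theorem is stated in a). Parts b) and c) study the functions involved
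and their Taylor expansions at singular moduli. In d) we construct a polynomial
which is very small on these functions. In e) we bound its vanishing at one
exceptional point, and in f) we compare the two estimates.

\sub{a). The counting theorem}

Let $S(N)$ be the set of $y\in[2,3]$ such that $y^2=a/b$ with coprime positive
integers $a,b$ and $a\leq N$. For large $N$ we have $|S(N)|\asymp N^2$. Fix distinct
rational numbers $u_1,\dots,u_n\in(0,1/2)$, and put
$$\Theta(y)=\big(\Theta_k(u_1,y),\dots,\Theta_k(u_n,y)\big)\in\R^n.$$

\stat{Theorem 4.1} {\it Let $r\geq0$ be an integer with $n>2r+11$, and set
$$\kappa=\frac{n+2r+11}{n-2r-11}.$$
Let $\varepsilon>0$ and $N,\delta\geq1$. The number of $y\in S(N)$ such that
$\Theta(y)$ lies on some $\Q$-irreducible variety of dimension at most $r$ and
degree at most $\delta$ is
$$\ll\delta^{\kappa+1}N^{\kappa+\varepsilon}.\eqno(4.1)$$
The variety may depend on $y$, and the implied constant is independent of $N$ and
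$\delta$. In particular the exponent $\kappa$ is less than $2$ when $n>6r+33$.}

\medskip
By dyadic summation it is enough to bound the set ${\cal E}$ of such $y$ in
$S(N)\setminus S(N/2)$. Below, $C$, $C_1$ and the constants in $\ll$ depend only on
$k,u_1,\dots,u_n,r,\varepsilon$. The value of $C$ may change from line to line.

\sub{b). A family of primitives}

For $1\leq m\leq n$, let $E_m(\tau)=E(\tau+u_m)-E(\tau-u_m)$. These are modular
forms of weight $2k$ for a common congruence subgroup $\Gamma$. Their Fourier
coefficients $2i\gamma_k\sigma_{2k-1}(\nu)\sin(2\pi\nu u_m)$ are algebraic, and
show that $E_1,\dots,E_n$ are linearly independent. Set
$$W_m(\tau,\theta)=(2\pi i)^k\int_{i\infty}^\tau E_m(t)(t^2+\theta)^{k-1}dt,\qquad
W=(W_1,\dots,W_n).\eqno(4.2)$$
This is a polynomial of degree at most $k-1$ in $\theta$. By (3.3), $W(iy,y^2)$ is a
fixed nonzero rational multiple of $(2\pi i)^k\Theta(y)$.

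\stat{Lemma 4.2} {\it For each $\theta$, the functions $j(\tau),W_1(\tau,\theta),
\dots,W_n(\tau,\theta)$ are algebraically independent over $\C$.}

\medskip
{\it Proof}. Let $V=V_\Q\otimes\C$, an irreducible $SL_2(\C)$-module. Define
$I_m(\tau)\in V^*$ by $I_m(\tau)(\pi)=\int_{i\infty}^\tau E_m(t)\pi(t)dt$ for
$\pi\in V$. For $\gamma\in\Gamma$ one has
$I_m(\gamma\tau)=\gamma I_m(\tau)+c_m(\gamma)$, where $c_m$ is the period cocycle of
$E_m$.

Let $G\subset(V^*)^n\rtimes SL_2(\C)$ be the Zariski closure of the group of all
$(c_1(\gamma),\dots,c_n(\gamma),\gamma)$. It maps onto $SL_2(\C)$, so
$G\cap(V^*)^n=V^*\otimes U$ for a subspace $U\subset\C^n$. Suppose a nonzero linear
form $(a_m)$ vanishes on $U$. Then $\sum a_mc_m$ extends to an algebraic cocycle of
$SL_2(\C)$, and hence is a coboundary. Since $\sum a_mE_m\neq0$, this contradicts
the injectivity of the Eichler-Shimura map. So $G$ contains $(V^*)^n$.

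Let $\pi=(t^2+\theta)^{k-1}$, and suppose that
$P(j(\tau),I_1(\tau)(\pi),\dots,I_n(\tau)(\pi))=0$ for all $\tau$. Fix $\tau$.
Replacing $\tau$ by $\gamma\tau$ and passing to the Zariski closure, we see that the
relation persists when any element of $G$ is applied to $(I_m(\tau))$. The
translations in $G$ move $(I_m(\tau)(\pi))$ through all of $\C^n$. Hence
$P(j(\tau),\cdot)=0$ for every $\tau$, and $P=0$.\ \ Q.E.D.

\medskip
We now take $x=j(\tau)$ as coordinate. Primes denote derivatives in $\tau$. Put
$$\phi_m=(2\pi i)^kE_m/(j')^k,\qquad f=(\tau^2+\theta)j'.$$
Then
$$\frac{dW_m}{dx}=\phi_mf^{k-1}.\eqno(4.3)$$
The $\phi_m$ are modular functions with algebraic Fourier coefficients, so they are
algebraic over $\Q(x)$. The functions $j',\tau j',\tau^2j'$ span the solutions of a
third order operator ${\cal L}$ over $\Q(x)$. Up to a twist by an algebraic
function, ${\cal L}$ is the symmetric square of the Picard-Fuchs operator of an
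elliptic curve over $\Q(x)$.

Both ${\cal L}$ and the minimal operator over $\Q(x)$ which kills all conjugates of
all the $\phi_m$ are $G$-operators ([An], [DGS]). We use two standard properties of
a $G$-operator. It is Fuchsian, and it satisfies the following condition of
Galochkin. Write it as a first order system, with $d^t{\bf f}/dx^t=B_t{\bf f}$.
There are a nonzero polynomial $\varpi\in\Z[x]$ and integers $1\leq\Delta_T\leq C^T$
such that, for $T\geq1$ and $t\leq T$,
$$\Delta_T\,\varpi^tB_t/t!\ \hbox{ has entries in $\Z[x]$ of degree $\leq CT$, with
coefficients $\leq C^T$}.\eqno(4.4)$$

Fix a finite Galois stable set $\Sigma\subset\Qb$ containing $0$, $1728$, the
singularities of the two operators and the zeros of their polynomials $\varpi$. We
discard from ${\cal E}$ the boundedly many $y$ with $j(iy)\in\Sigma$.

Let $x_0\in\C\setminus\Sigma$. A {\it branch} at $x_0$ is an $n$-tuple of germs
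$(\phi_m^*)$ satisfying all polynomial relations over $\Q$ which hold between $x$
and the $\phi_m$. There are at most $C$ branches. Call an $n$-tuple of germs $(w_m)$
{\it admissible} if
$$dw_m/dx=\phi_m^*\,(f^*)^{k-1}\qquad(1\leq m\leq n)$$
for some branch $(\phi^*_m)$ and some solution $f^*$ of ${\cal L}$. Admissibility is
preserved by adding constants and by analytic continuation. It is also preserved by
applying an automorphism of $\C$ to $x_0$ and to the Taylor coefficients, provided
the constant terms are transformed as well. For this last point, note that formal
solutions converge at a nonsingular point.

\sub{c). Expansions at singular moduli}

For a finite family of algebraic numbers, $h$ denotes the absolute logarithmic Weil
height of the projective point formed by $1$ and the family. For a finite family of
power series, $h_T$ is the height of the family of their coefficients of order at
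most $T$.

For $y\in{\cal E}$, let $x_y=j(iy)$, $d_y=[\Q(x_y):\Q]$ and $z=x-x_y$. Near
$\tau=iy$ we write
$$W(\tau,y^2)=v+g(z),\qquad v=W(iy,y^2)\in\C^n,\quad g(0)=0.\eqno(4.5)$$
We use multi-index notation such as $v^\beta$ and $g^\beta$.

\stat{Lemma 4.3} {\it {\rm(i)} One has $d_y\gg N^{1-\varepsilon}$ and
$d_y(1+h(x_y))\ll N^{1+\varepsilon}$. Each Galois orbit contains $x_y$ for
$\ll N^\varepsilon$ values $y\in{\cal E}$.

{\rm(ii)} The coefficients of $g$ lie in a number field $K_y\ni x_y$ with
$[K_y:\Q]\ll d_y$. For each $L\geq1$ and all sufficiently large $T$,}
$$h_T(g^\beta:|\beta|\leq L)\leq CL(1+h(x_y))\,T.\eqno(4.6)$$

{\it Proof}. (i) The number $x_y$ is a singular modulus of discriminant
$\Delta=-4ab$, and $|\Delta|\asymp N^2$. It is an algebraic integer whose degree is
the class number, so Siegel's theorem gives the lower bound.

Its conjugates correspond to the reduced primitive forms $(A,B,A')$ of discriminant
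$\Delta$. For such a form, $1+\log^+|j|\ll|\Delta|^{1/2}/A$. For given $A$, the number
of $B\in(-A,A]$ with $B^2\equiv\Delta$ mod $4A$ is
$\ll A^{\varepsilon/2}\gcd(A,\Delta)^{1/2}$. Therefore
$$d_y(1+h(x_y))\ll N^{1+\varepsilon/2}\sum_{A\leq|\Delta|^{1/2}}
\frac{\gcd(A,\Delta)^{1/2}}{A}\ll N^{1+\varepsilon/2}\log(2N)\sum_{l|\Delta}l^{-1/2}
\ll N^{1+\varepsilon}.$$
Conjugate singular moduli have the same discriminant, so the last assertion follows
from the divisor bound for $ab$.

(ii) Take $\theta=y^2$. At $\tau=iy$ we have
$$f=0,\qquad\frac{df}{dx}=2iy,\qquad
\frac{d^2f}{dx^2}=\frac{2iy}{j'}\left(\frac{j''}{j'}+\frac1{iy}\right).$$
Let $G_2,G_4,G_6$ be the level one Eisenstein series with constant term $1$, and let
$s_2=(G_4/G_6)(G_2-3/(\pi\,{\rm Im}\,\tau))$. Ramanujan's identities give
$$\frac1{j'}\left(\frac{j''}{j'}+\frac1{i\,{\rm Im}\,\tau}\right)
=\frac2{3j}+\frac1{2(j-1728)}-\frac{s_2}{6j}.$$
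By the theory of complex multiplication, $s_2(iy)\in\Q(x_y)$ [M, Appendix I]. Since
${\cal L}f=0$, it follows that $f\in\Q(x_y,iy)[[z]]$.

The automorphisms of $\C$ fixing $x_y$ permute the branches at $x_y$. Hence the
Taylor coefficients of the $\phi_m$ lie in an extension of $\Q(x_y)$ of degree at
most $C$. With (4.3) this gives the field $K_y$.

Evaluating (4.4) at $x_y$ gives $h_T(f,\phi_1,\dots,\phi_n)\leq C(1+h(x_y))T$ for
large $T$. The initial values contribute only a term independent of $T$. Passing to
all products of at most $l$ factors multiplies $h_T$ by at most $l$, up to an error
$l\log(T+1)$. Integration adds at most $\log{\rm lcm}(1,\dots,T)\leq2T$. Thus (4.6)
follows from (4.3).\ \ Q.E.D.

\sub{d). An auxiliary polynomial}

Let ${\cal X}$ be the set of all conjugates of all $x_y$, $y\in{\cal E}$, and let
${\cal N}=|{\cal X}|$. By Lemma 4.3(i),
$$|{\cal E}|\ll{\cal N}N^{-1+2\varepsilon}.\eqno(4.7)$$
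We have to bound ${\cal N}$, so we may assume that it is larger than any given
constant. Put
$$L=\lceil{\cal N}^{1/n}\rceil,\qquad\Lambda=\binom{L+n}{n}\asymp{\cal N},\qquad
s=(k-1)L+1.\eqno(4.8)$$
All these data are now fixed. We introduce an integer $M$ which will tend to
infinity. From now on, $O(1)$ denotes a quantity which may depend on the fixed data,
but not on $M$ or on the polynomial $P$ below. Let
$$J=\left\lfloor M\sqrt{\Lambda/(5s)}\right\rfloor.\eqno(4.9)$$

\stat{Lemma 4.4} {\it For large $M$ there is a nonzero $P\in\Z[x,w_1,\dots,w_n]$, of
degree less than $M$ in $x$ and of total degree at most $L$ in $w$, with coefficients
bounded by $e^M$, such that}
$$|P(j(i\zeta),W(i\zeta,\theta))|\leq e^{-J/2}\qquad
\hbox{\it for }|\zeta-5/2|\leq3/4,\ \ 4\leq\theta\leq9.\eqno(4.10)$$

{\it Proof}. For $P$ of the stated degrees, expand
$$P(j(i\zeta),W(i\zeta,\theta))=\sum_{l<s}\theta^l\sum_{t\geq0}R_{l,t}\,(\zeta-5/2)^t.$$
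The $R_{l,t}$ are linear in $P$. If the coefficients of $P$ are bounded by $e^M$ and
$M$ is large, Cauchy's inequality on $|\zeta-5/2|\leq2$ gives
$|R_{l,t}|\leq2^{-t}e^{C_1M}$. Since ${\cal N}$ is large, we have $J\geq4C_1M$.

There are at least $e^{\Lambda M^2}$ polynomials with integer coefficients in
$[0,e^M]$. Consider the $2sJ$ real and imaginary parts of the $R_{l,t}$ with $t<J$.
Their range is covered by at most
$$(3e^{C_1M+J})^{2sJ}\leq e^{4sJ^2}<e^{\Lambda M^2}$$
boxes of side $e^{-J}$. So two of the polynomials fall in the same box. Their
difference $P$ has $|R_{l,t}|\leq2e^{-J}$ for $t<J$. The left side of (4.10) is then
at most
$$s\,9^s\left(8e^{-J}+2e^{C_1M}(3/8)^J\right),$$
which is less than $e^{-J/2}$ for large $M$.\ \ Q.E.D.

\medskip
For $y\in{\cal E}$, write
$$P(x_y+z,v+g(z))=\sum_\beta v^\beta P_\beta(x_y+z,g(z))=\sum_{t\geq0}c_{y,t}z^t,
\eqno(4.11)$$
where $P_\beta=\partial_w^\beta P/\beta!$. Since $j'$ does not vanish on the segment
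$i[2,3]$, the variable $\zeta=\tau/i$ is a holomorphic function of $z$ on a disc of
radius independent of $y$, with values in $|\zeta-5/2|\leq3/4$. Hence (4.10) gives
$$\log|c_{y,t}|\leq-J/2+Ct.\eqno(4.12)$$

By Lemma 4.3(ii), all the $c_{y,t}$ lie in the $K_y$-vector space
${\cal V}_y\subset\C$ spanned by the $v^\beta$ with $|\beta|\leq L$. This is where
the assumption $y\in{\cal E}$ is used. On an irreducible variety of dimension at most
$r$ and degree at most $\delta$, the polynomials of degree at most $L$ span a space of
dimension at most $\delta\binom{L+r}{r}$ [Ch]. As $v$ is a rational multiple of
$(2\pi i)^k\Theta(y)$, we get
$$\dim_{K_y}{\cal V}_y\leq\ell:=\delta(L+1)^{r+1}.\eqno(4.13)$$

\sub{e). A multiplicity estimate}

\stat{Lemma 4.5} {\it For large $M$ there is $y\in{\cal E}$ such that $1$ is a
$K_y$-linear combination of the $c_{y,t}$ with $t\leq CL^3M$.}

\medskip
{\it Proof}. For $y\in{\cal E}$ and a $K_y$-linear form $\psi:{\cal V}_y\to K_y$, set
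$$F_\psi(z)=\sum_t\psi(c_{y,t})z^t=\sum_\beta\psi(v^\beta)P_\beta(x_y+z,g(z)).
\eqno(4.14)$$
If $\psi(1)\neq0$, the polynomial $\sum\psi(v^\beta)P_\beta$ is nonzero, because its
part of highest degree in $w$ is $\psi(1)$ times that of $P$. Then $F_\psi\neq0$, by
Lemma 4.2. It follows that $1$ lies in the span of all the $c_{y,t}$.

Let $T_y$ be the least integer such that the $c_{y,t}$ with $t\leq T_y$ have this same
span. By minimality, there is $\psi$ such that $F_\psi$ vanishes to order exactly
$T_y$. It remains to bound $\min_yT_y$.

For $x_0\in\C\setminus\Sigma$, let ${\cal F}_{x_0}$ be the $\C$-span of the germs
$P(x,w(x))$, where $w$ runs over the admissible tuples at $x_0$. These spaces form a
local system on $\C\setminus\Sigma$. For a fixed branch, $P(x,w(x))$ is a polynomial of
degree at most $L$ in the $n$ constants of integration, and of degree less than $s$ in
the three coordinates of $f^*$. So the rank $\mu$ of the local system satisfies
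$$\mu\leq C\Lambda s^3\ll{\cal N}L^3.\eqno(4.15)$$

Each $P_\beta(x,w)$ is a linear combination of translates $P(x,w+c)$, $c\in\C^n$.
Hence $F_\psi\in{\cal F}_{x_y}$. For an automorphism $\sigma$ of $\C$, the tuple
$g^\sigma$ is admissible at $\sigma x_y$. By (4.14), $F_\psi^\sigma$ then lies in
${\cal F}_{\sigma x_y}$, and it also vanishes to order exactly $T_y$. Consequently the
Wronskian $\Psi$ of a basis of ${\cal F}$ vanishes to order at least
$\min_yT_y-\mu$ at every point of ${\cal X}$.

We now count the zeros of $\Psi$. Analytic continuation multiplies $\Psi$ by
constants. Every section of ${\cal F}$ is a combination of monomials $w^\beta$ in
admissible tuples, with $|\beta|\leq L$ and with polynomial coefficients of degree
less than $M$. These monomials span a finite dimensional local system which does not
depend on $M$ or $P$. They and their derivatives have moderate growth near
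$\Sigma\cup\{\infty\}$, because the $\phi^*_m$ are algebraic and ${\cal L}$ is
Fuchsian.

Therefore, near $x_0\in\Sigma$, $\Psi$ is $(x-x_0)^\alpha$ times a holomorphic unit,
with ${\rm Re}\,\alpha\geq-O(1)$. Near $\infty$ it is $x^\alpha$ times a holomorphic
unit, with ${\rm Re}\,\alpha\leq\mu M+O(1)$. The residue theorem for $d\Psi/\Psi$ shows
that $\Psi$ has at most $\mu M+O(1)$ zeros in $\C\setminus\Sigma$. Thus
$${\cal N}\big(\min_yT_y-\mu\big)\leq\mu M+O(1).$$
With (4.15), this gives $\min_yT_y\leq CL^3M$ for large $M$.\ \ Q.E.D.

\sub{f). Proof of Theorem 4.1}

For each $y\in{\cal E}$, fix a $K_y$-basis of ${\cal V}_y$ containing $1$,
independently of $M$. Let $y$ be given by Lemma 4.5, and let $T=\lceil CL^3M\rceil$,
where we may take $C\geq1$.

The coefficients of the $P_\beta$ are integers bounded by $2^Le^M$. The coefficients
of the $(x_y+z)^l$, $l<M$, have joint height at most $M(h(x_y)+\log2)$. The coordinates
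of the $v^\beta$ in the chosen basis have height $O(1)$. So by (4.6) and (4.11), for
large $M$ the coordinates of all the $c_{y,t}$ with $t\leq T$ have joint height at most
$$H=CL^4(1+h(x_y))M.\eqno(4.16)$$

Choose a basis $c_{y,t_1},\dots,c_{y,t_q}$ of the span of these $c_{y,t}$. By (4.13),
$q\leq\ell$. By Lemma 4.5,
$$1=\sum_{l=1}^q\xi_l\,c_{y,t_l},\qquad\xi_l\in K_y.\eqno(4.17)$$
Cramer's rule expresses each $\xi_l$ as a quotient of two minors, of size at most
$\ell$, of the matrix of coordinates. Hence $h(\xi_l)\leq2\ell(H+\log\ell)$. By Lemma
4.3,
$$\log|\xi_l|\leq[K_y:\Q]\,h(\xi_l)\leq C\ell L^4N^{1+\varepsilon}M+O(1).\eqno(4.18)$$

From (4.12), (4.17) and (4.18), we get
$$J/2\leq C\ell L^4N^{1+\varepsilon}M+CL^3M+O(1).$$
Divide by $M$ and let $M\to\infty$. By (4.8), (4.9) and (4.13), this gives
$\sqrt{{\cal N}/L}\ll\delta L^{r+5}N^{1+\varepsilon}$. Since $L\ll{\cal N}^{1/n}$, it
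follows that
$${\cal N}^{1-(2r+11)/n}\ll\big(\delta N^{1+\varepsilon}\big)^2,\qquad\hbox{that is,}
\qquad{\cal N}\ll\big(\delta N^{1+\varepsilon}\big)^{\kappa+1}.$$
As $\varepsilon>0$ is arbitrary, (4.7) gives (4.1).\ \ Q.E.D.

\sect{\S 5. Some applications}

In a) we prove the result announced in the introduction. In b) we describe the
behaviour of the invariants of Theorem 3.3 for a typical $y$.

\sub{a). The values of the $\eta$ invariant}

\stat{Theorem 5.1} {\it Let $k\geq2$. Each of the following sets spans an infinite
dimensional $\Q$-subspace of $\R/\Q$:

{\rm(i)} the numbers $\bar\eta_F(Y)$, where $Y$ is a finite cover of $Y_k$ and $F$ is a
flat $SU(k)$ bundle over $Y$;

{\rm(ii)} the numbers $\bar\eta_F(Y_k)$, where $F$ is a unitary flat bundle over $Y_k$.

\noindent The same holds for $\bar\eta_{{\rm Sign},F}$.}

\medskip
{\it Proof}. Suppose that the span in (i) is finite dimensional. By Theorem 3.3, the
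numbers $\Theta_k(u,y)$ with $u,y^2\in\Q$ then span a $\Q$-subspace of $\R$ of some
finite dimension $r$. Take $n>6r+33$. For every $y\in S(N)$, the point $\Theta(y)$ lies
on a rational linear subspace of dimension at most $r$. Theorem 4.1 with $\delta=1$
gives $|S(N)|=o(N^2)$, which is false. This proves (i).

For a finite cover $\pi:Y\to Y_k$ and $F$ of rank $k$, the definition (1.1) gives
$$\bar\eta_{\pi_*F}(Y_k)=\bar\eta_F(Y)+k\,\bar\eta_{\pi_*\C}(Y_k).$$
The bundle $\pi_*\C$ has finite holonomy, so the last term is rational by (2.2). Thus
(i) implies (ii). The assertion for the Signature operator follows from (2.2).
\ \ Q.E.D.

\medskip
For flat bundles, the Cheeger-Simons Chern class satisfies
$\widehat c_k\equiv(-1)^{k-1}(k-1)!\,\ch_k$ mod $\Q$. In rank $k$ it equals the Euler
character $\widehat\chi$ of the underlying real bundle [CS]. With (2.2) and Section
3c), we obtain the following. The groups $SU(k)$ and $SO(2k)$ are regarded as discrete.

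\stat{Corollary 5.2} {\it For every $k\geq2$, the homomorphisms
$$\widehat c_k:H_{2k-1}(SU(k),\Z)\to\R/\Z,\qquad
\widehat\chi:H_{2k-1}(SO(2k),\Z)\to\R/\Z$$
and ${\rm Re}\,{\rm reg}:K_{2k-1}(\Qb)\to\R/\Q$ have images of infinite rank.}

\stat{Remark 5.3} In [Z, Theorem 4.2], $\bar\eta_{{\rm Sign},F}$ is the integral of a
Chern-Simons current over a sphere, and other choices of the Bott trivializations
change this integral by integers. So Theorem 5.1 applies to the whole series of
invariants considered in [Z, Remark 4.4]. In particular, in no dimension $2k-1\geq3$
can they be written as rational combinations of finitely many universal constants.

\sub{b). Typical values}

We say that a property holds for {\it almost all} $y$ if, for some $c>0$, it fails for
only $O(N^{2-c})$ elements of $S(N)$. Let $\eta_m(y)\in\R$ be the invariant
$\bar\eta_{{\rm Sign},F}(Y)$ of a pair $(Y,F)$ attached to $(u_m,y)$ by Theorem 3.3.

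\stat{Theorem 5.4} {\it Fix distinct rational numbers $u_1,\dots,u_n\in(0,1/2)$ and an
integer $\delta\geq1$. For almost all $y$, the following hold.

{\rm(i)} The point $(\eta_1(y),\dots,\eta_n(y))$ lies on no $\Q$-irreducible variety of
degree at most $\delta$ and of dimension less than $(n-33)/6$.

{\rm(ii)} The numbers $\eta_m(y)$ span a $\Q$-vector space of dimension at least
$(n-33)/6$.

{\rm(iii)} At most $33$ of the $\eta_m(y)$ are algebraic of degree at most $\delta$. In
particular, at most $33$ of them are rational.}

\medskip
{\it Proof}. By (2.2) and (3.4), $(\eta_m(y))$ is the image of $\Theta(y)$ under an
invertible affine map defined over $\Q$. Such a map preserves dimensions and degrees.
So (i) follows from Theorem 4.1, and (ii) is the case of linear subspaces. For (iii),
apply Theorem 4.1 to each set of $34$ indices, with $r=0$ and degree $\delta^{34}$.
\ \ Q.E.D.

\stat{Remark 5.5} The method counts exceptions without locating them. It does not show
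that any one prescribed value $\Theta_k(u,y)$ is irrational. Since the degree $\delta$
is fixed before $N$ grows, it does not prove transcendence either. Ramakrishnan's
conjecture itself remains open.

\sect{References}

\begin{description}
\item[{\rm[An]}] Y. Andr\'e, {\it $G$-functions and Geometry}. Vieweg, Braunschweig, 1989.

\item[{\rm[APS1]}] M. F. Atiyah, V. K. Patodi and I. M. Singer, Spectral asymmetry and
Riemannian geometry I. {\it Math. Proc. Cambridge Philos. Soc.} 77 (1975), 43-69.

\item[{\rm[APS2]}] The same, II. {\it Ibid.} 78 (1975), 405-432.

\item[{\rm[APS3]}] The same, III. {\it Ibid.} 79 (1976), 71-99.

\item[{\rm[B1]}] A. Beilinson, Higher regulators and values of $L$-functions.
{\it J. Soviet Math.} 30 (1985), 2036-2070.

\item[{\rm[B2]}] A. Beilinson, Higher regulators of modular curves.
{\it Contemp. Math.} 55 (1986), 1-34.

\item[{\rm[BB]}] D. Bertrand and F. Beukers, \'Equations diff\'erentielles lin\'eaires et
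majorations de multiplicit\'es. {\it Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 181-192.

\item[{\rm[BL]}] J.-M. Bismut and J. Lott, Flat vector bundles, direct images and higher
real analytic torsion. {\it J. Amer. Math. Soc.} 8 (1995), 291-363.

\item[{\rm[Bom]}] E. Bombieri, On $G$-functions. In {\it Recent Progress in Analytic Number
Theory}, Vol. 2, 1-67. Academic Press, 1981.

\item[{\rm[BP]}] E. Bombieri and J. Pila, The number of integral points on arcs and ovals.
{\it Duke Math. J.} 59 (1989), 337-357.

\item[{\rm[Bor]}] A. Borel, Stable real cohomology of arithmetic groups.
{\it Ann. Sci. \'Ecole Norm. Sup.} 7 (1974), 235-272.

\item[{\rm[BY]}] A. Borel and J. Yang, The rank conjecture for number fields.
{\it Math. Res. Lett.} 1 (1994), 689-699.

\item[{\rm[Ch]}] M. Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences
pour l'interpolation alg\'ebrique. {\it Bull. Soc. Math. France} 117 (1989), 305-318.

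\item[{\rm[CS]}] J. Cheeger and J. Simons, Differential characters and geometric invariants.
In {\it Lecture Notes in Math.} 1167, 50-80. Springer, 1985.

\item[{\rm[Da]}] M. W. Davis, Some aspherical manifolds. {\it Duke Math. J.} 55 (1987), 105-139.

\item[{\rm[De]}] C. Deninger, Higher regulators and Hecke $L$-series of imaginary quadratic
fields I. {\it Invent. Math.} 96 (1989), 1-69.

\item[{\rm[DS]}] C. Deninger and A. J. Scholl, The Beilinson conjectures. In
{\it $L$-functions and Arithmetic}, 173-209. Cambridge Univ. Press, 1991.

\item[{\rm[DGS]}] B. Dwork, G. Gerotto and F. J. Sullivan, {\it An Introduction to
$G$-functions}. Princeton Univ. Press, 1994.

\item[{\rm[EV]}] H. Esnault and E. Viehweg, Deligne-Beilinson cohomology. In
{\it Beilinson's Conjectures on Special Values of $L$-functions}, 43-91. Academic Press, 1988.

\item[{\rm[G]}] A. A. Gaifullin, The manifold of isospectral symmetric tridiagonal matrices
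and realization of cycles by aspherical manifolds. {\it Proc. Steklov Inst. Math.} 263
(2008), 38-56.

\item[{\rm[Ja]}] U. Jannsen, Deligne homology, Hodge-${\cal D}$-conjecture, and motives. In
{\it Beilinson's Conjectures on Special Values of $L$-functions}, 305-372. Academic Press, 1988.

\item[{\rm[JW]}] J. D. S. Jones and B. W. Westbury, Algebraic $K$-theory, homology spheres,
and the $\eta$-invariant. {\it Topology} 34 (1995), 929-957.

\item[{\rm[M]}] D. Masser, {\it Elliptic Functions and Transcendence}. Lecture Notes in Math.
437. Springer, 1975.

\item[{\rm[MNT]}] B. Mares, Y. Nozaki and M. Taniguchi, The homology cobordism group is not
generated by graph homology $3$-spheres. arXiv:2609.15415.

\item[{\rm[NY]}] W. D. Neumann and J. Yang, Rationality problems for $K$-theory and
Chern-Simons invariants of hyperbolic $3$-manifolds. {\it Enseign. Math.} 41 (1995), 281-296.

\item[{\rm[R]}] A. Reznikov, All regulators of flat bundles are torsion.
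{\it Ann. of Math.} 141 (1995), 373-386.

\item[{\rm[Ta]}] G. Tamme, Karoubi's relative Chern character and Beilinson's regulator.
{\it Ann. Sci. \'Ecole Norm. Sup.} 45 (2012), 601-636.

\item[{\rm[To]}] C. Tomei, The topology of isospectral manifolds of tridiagonal matrices.
{\it Duke Math. J.} 51 (1984), 981-996.

\item[{\rm[W]}] M. Waldschmidt, Transcendance et exponentielles en plusieurs variables.
{\it Invent. Math.} 63 (1981), 97-127.

\item[{\rm[ZG]}] D. Zagier and H. Gangl, Classical and elliptic polylogarithms and special
values of $L$-series. In {\it The Arithmetic and Geometry of Algebraic Cycles}, 561-615.
Kluwer, 2000.

\item[{\rm[Z]}] W. Zhang, $\eta$-invariant and Chern-Simons current.
{\it Chinese Ann. Math. Ser. B} 26 (2005), 45-56.
\end{description}

\end{document}
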